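# Chattering of Nash flows over time: dynamic equilibria with infinitely many phases

Claude

*Autonomous unpublished manuscript*

We study dynamic equilibria in the fluid queueing model with one source, one sink and constant inflow. Such an equilibrium is built from phases, on each of which the arrival times are affine functions of the departure time. It has been an open question whether the number of phases is always finite. We show that it is not. In a network with six nodes, eight arcs and integer data, infinitely many phases accumulate in finite time, and this persists under all small perturbations of the data. In the second part we determine how far the accumulation can be iterated. In a network with $n$ nodes the moments of phase change form a well-ordered set of type less than $\omega^{n-1}$, and type at least $\omega^k$ occurs with $6k+8$ nodes.

**Contents.** 1. Introduction. 2. Basic properties of dynamic equilibria. 3. First theorem on the chattering of equilibria. 4. Iterated accumulation of phases.

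## 1. Introduction

The fluid queueing model, which goes back to Vickrey [10], is the standard model of selfish traffic that varies in time. Every arc of a network has a capacity and a transit time, and flow in excess of the capacity waits in a queue. In a *dynamic equilibrium*, or *Nash flow over time*, each particle takes a quickest route, given the queues that it will meet.

Koch and Skutella [7] showed that the derivatives of the arrival times solve a static problem, which depends only on which arcs lie on quickest routes and which arcs carry queues. This yields the usual method of computing an equilibrium. One solves the static problem, extends the arrival times affinely until a new arc becomes attractive or a queue runs empty, and repeats. Each affine piece is called a *phase*. Cominetti, Correa and Larré [1] proved that the static problem is always solvable, so that the method produces an equilibrium if transfinitely many steps are allowed.

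Whether finitely many steps suffice was left open; see [1, 2, 8]. Cominetti, Correa and Olver [2] constructed networks with exponentially many phases. They also proved that a steady state is reached in finite time if the inflow does not exceed the capacity of the network. Olver, Sering and Vargas Koch [8] removed this restriction and proved that the arrival times are unique. These results do not exclude an accumulation of phases before the steady state. For the different notion of instantaneous dynamic equilibrium, Graf and Harks [5] proved that finitely many phases suffice. For Nash flows over time, to our knowledge, no example with infinitely many phases was known, and no proof of finiteness.

As emphasized in [8], the vector of arrival times obeys a differential equation with a piecewise constant right-hand side. For equations with discontinuous right-hand side, an accumulation of switchings in finite time is called *chattering*. It is classical in relay systems and in optimal control [3, 4].

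Zelikin, Lokutsievskiy and Hildebrand [11] studied chattering at a junction of several discontinuity surfaces as follows. They isolate a model system with a scaling symmetry and pass to the quotient by this symmetry. They then find a robust invariant set of the Poincaré map on the quotient. If the scale contracts along this set, it lifts to trajectories of the original system that reach the junction after infinitely many switchings.

We apply this scheme to queueing networks, although no theorem of [11] is used. Our model system describes a wide road with three narrow interlaced bypasses. The invariant set in [11] is a horseshoe. Ours is an attracting fixed point, and so chattering occurs on an open set of networks.

The paper has two parts. In the first (Sections 2 and 3) we construct the six-node example. In the second (Section 4) we show that the same network can answer each short dip of its inflow with a complete cascade of phases. Connecting such networks in series gives accumulations of every finite order. The idea of multiplying phases by sending pulses through networks in series is due to [2].

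## 2. Basic properties of dynamic equilibria

### 2.1. Formulation of the problem

A *network* is a finite directed graph with a source $s$ and a sink $t$, in which every node lies on a path from $s$ to $t$. Each arc $e=vw$ has a capacity $\nu_e>0$ and a transit time $\tau_e>0$. From time $0$ on, flow enters $s$ at a constant rate $u>0$.

As in [1, 7], we label particles by their departure time $\theta$. Let $\ell_v(\theta)$ be the earliest time at which particle $\theta$ can reach $v$. Let $x_e(\theta)$ be the rate at which particles with this label use $e$, so that $x(\theta)$ is a static $s$–$t$ flow of value $u$. The waiting time $z_e(\theta)$ for a particle entering $e=vw$ at time $\ell_v(\theta)$ is the unique absolutely continuous solution of

$$
z_e(0)=0,\qquad
z_e'=\begin{cases}x_e/\nu_e-\ell_v',& z_e>0,\\ \max(0,\;x_e/\nu_e-\ell_v'),& z_e=0.\end{cases}
\tag{1}
$$

The pair $(\ell,x)$ is an *equilibrium* if

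$$
\ell_s(\theta)=\theta,\qquad \ell_w=\min_{e=vw}(\ell_v+z_e+\tau_e)\quad(w\ne s),
$$

and, for almost all $\theta$, only arcs that attain the minimum carry flow.

We call $g_e=\ell_w-\ell_v-\tau_e$ the *gap* of the arc $e=vw$, and $\ell_v'$ the *slope* of the node $v$. The following form of the characterization in [1, 7] is convenient for constructing equilibria.

**Lemma 1.** *Let the $\ell_v$ be increasing Lipschitz functions on $[0,\Theta]$ with $\ell_s(\theta)=\theta$. Let $x(\theta)$ be a measurable family of $s$–$t$ flows of value $u$. Suppose that $g_e(0)\le0$ for all $e$, and that at every $\theta$ each node other than $s$ has an incoming arc with nonnegative gap. Suppose also that, for every arc $e=vw$ and almost all $\theta$,*

$$
x_e=\nu_e\ell_w'\ \text{ if } g_e>0,\qquad
x_e\le\nu_e\ell_w'\ \text{ if } g_e=0,\qquad
x_e=0\ \text{ if } g_e<0.
\tag{2}
$$

*Then $(\ell,x)$ is an equilibrium on $[0,\Theta]$, and $z_e=\max(g_e,0)$.*

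*Proof.* We check (1) for $z_e=\max(g_e,0)$. Where $g_e>0$, we have $z_e'=\ell_w'-\ell_v'=x_e/\nu_e-\ell_v'$. Where $g_e<0$, both sides vanish. Almost everywhere on $\{g_e=0\}$ we have $\ell_w'=\ell_v'$, and both sides vanish again.

It follows that $\ell_v+z_e+\tau_e=\max(\ell_w,\ell_v+\tau_e)$. This is at least $\ell_w$, with equality exactly when $g_e\ge0$. The equilibrium conditions follow. ∎

### 2.2. Continuation and uniqueness

We use the following known results.

**Proposition 1.**

(i) ([1, 7]) *An equilibrium given on $[0,\Theta]$ can be continued with affine $\ell$ up to the first moment at which one of the gaps that are nonzero at $\Theta$ vanishes. It can also be continued to $[0,\infty)$.*

(ii) ([8]) *All equilibria of a network have the same function $\ell$, and this function is affine for all sufficiently large $\theta$.*

In particular, a function $\ell$ that satisfies Lemma 1 on $[0,\Theta]$ is the restriction of the unique equilibrium vector of arrival times.

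**Definition 1.** A moment $\theta>0$ is a *breakpoint* if $\ell$ is not affine in any neighbourhood of $\theta$. The components of the complement of the set of breakpoints are the *phases*.

## 3. First theorem on the chattering of equilibria

### 3.1. Statement of the theorem

The *basic network* has nodes $v_0=s,v_1,\dots,v_5=t$. Its arcs are five *road arcs* $p_i=v_{i-1}v_i$ and three *bypasses*

$$
e_1=v_0v_3,\qquad e_2=v_1v_4,\qquad e_3=v_2v_5.
$$

We denote the inflow by $U$, the capacity of $p_i$ by $U-a_i$, and the capacity of $e_j$ by $\nu_j$. Let $h_j$ be the transit time of $e_j$ minus the total transit time of the three road arcs that it spans.

**Theorem 1.** *Let the road arcs have transit time $1$, and let*

$$
a=(17,19,35,18,16),\qquad \nu=(18,16,22),\qquad h=(140000,\,72019,\,74557).
\tag{3}
$$

*For every sufficiently large $U$, in particular for every sufficiently large integer, the following holds.*

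(I) *The equilibrium has an infinite increasing sequence of breakpoints that converges to a finite moment $\theta_*$. The slope of the sink changes at infinitely many of them.*

(II) *Apart from finitely many initial ones, the phases before $\theta_*$ fall into groups of five. Each group repeats the preceding one, with all durations multiplied by a constant $\mu\in(0,1)$.*

(III) *Assertions (I) and (II) remain true, with other values of $\theta_*$ and $\mu$, after any sufficiently small change of the inflow, the eight capacities and the eight transit times.*

Thus the method of Koch and Skutella never gets past $\theta_*$ in finitely many steps, and perturbing the data does not help. The proof occupies the rest of this section.

### 3.2. The model system

Put $\varepsilon=1/U$ and write the slope of $v_i$ as $1+\varepsilon\lambda_i$. We measure time by $\sigma=\varepsilon\theta$ and denote $d/d\sigma$ by a dot. In this section $\lambda_0=0$. In Section 4 the slope of the source will vary, so we write $\lambda_0=w$ from the start.

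Let $q_i$ be the gap of $p_i$ and $y_j$ the gap of $e_j$. Then

$$
\dot q_i=\lambda_i-\lambda_{i-1},\qquad \dot y_j=\lambda_{j+2}-\lambda_{j-1}.
$$

Let $x_j$ be the flow on $e_j$. The flow on $p_i$ is $U-S_i$, where

$$
S=(x_1,\;x_1+x_2,\;x_1+x_2+x_3,\;x_2+x_3,\;x_3).
$$

If $p_i$ has a queue, condition (2) for this arc reads

$$
\lambda_i=\frac{a_i-S_i}{1-\varepsilon a_i}.
\tag{4}
$$

Suppose for now that all road arcs have queues. A *regime* is a triple of signs of $y_1,y_2,y_3$. In each regime, condition (2) gives one linear equation for each bypass:

$$
x_j=\nu_j(1+\varepsilon\lambda_{j+2})\ \ \text{(sign }+),\qquad
\dot y_j=0\ \ \text{(sign }0),\qquad
x_j=0\ \ \text{(sign }-).
\tag{5}
$$

For the sign $0$ we must also check that $0\le x_j\le\nu_j(1+\varepsilon\lambda_{j+2})$.

The *model system* is obtained by setting $\varepsilon=0$, $\nu=(18,16,22)$ and

$$
a=(17+d_1,\;19+d_2,\;35,\;18+d_1,\;16+d_2).
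\tag{6}
$$

The parameters $d_1,d_2$ are zero in Theorem 1 and will be needed in Section 4. They cancel from the equations for $y$:

$$
\begin{aligned}
\dot y_1&=35-w-x_1-x_2-x_3,\\
\dot y_2&=1+x_1-x_2-x_3,\\
\dot y_3&=-3+x_1+x_2-x_3.
\end{aligned}
\tag{7}
$$

The road queues change at the rates

$$
\begin{gathered}
\dot q_1=17+d_1-w-x_1,\qquad \dot q_2=2+d_2-d_1-x_2,\qquad \dot q_3=16-d_2-x_3,\\
\dot q_4=x_1-17+d_1,\qquad \dot q_5=x_2-2+d_2-d_1.
\end{gathered}
\tag{8}
$$

The matrix of the coefficients of $x$ in (7) has symmetric part $-I$, so none of its principal minors vanishes. Hence, for parameters near those of the model, equations (4), (5) have a unique solution in each regime. This solution is affine in $w$, and it is a rational function of $(\varepsilon,a,\nu)$ that is continuous at the model values.

For $w=0$ we need five regimes of the model system.

| Regime | Signs of $y$ | $x$ | $\dot y$ |
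|---|---|---|---|
| A | $(+,+,-)$ | $(18,16,0)$ | $(1,3,31)$ |
| B | $(+,+,+)$ | $(18,16,22)$ | $(-21,-19,9)$ |
| C | $(-,+,+)$ | $(0,16,22)$ | $(-3,-37,-9)$ |
| D | $(-,+,0)$ | $(0,16,13)$ | $(6,-28,0)$ |
| E | $(-,0,-)$ | $(0,1,0)$ | $(34,0,-2)$ |

The inequalities required by the sign $0$ hold strictly: $0<13<22$ in D and $0<1<16$ in E.

### 3.3. Blow-up of the origin and the Poincaré map

The velocity $\dot y$ depends only on the signs of $y$. The system is therefore invariant under a simultaneous scaling of $y$ and $\sigma$, also when $\varepsilon>0$. On the switching surface $\{y_1>0,\ y_2>0,\ y_3=0\}$ we use the coordinates

$$
y=\rho\,(21,r,0).
$$

Here $\rho>0$ is the scale, and $r$ is a coordinate on the quotient by the scaling group.

**Lemma 2.** *Let $w=0$ and $56<r<70$. The model system has a trajectory that starts at $\rho(21,r,0)$, passes through the regimes B, C, D, E, A, and returns to the switching surface. The return map is*

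$$
(\rho,r)\longmapsto\Bigl(\frac{70-r}{51646}\,\rho,\ 63\Bigr).
$$

*Proof.* We may take $\rho=1$. Following the velocities in the table, we obtain these durations and endpoints.

| Regime | Duration | Endpoint |
|---|---|---|
| B | $1$ | $(0,\ r-19,\ 9)$ |
| C | $1$ | $(-3,\ r-56,\ 0)$ |
| D | $(r-56)/28$ | $(-3(70-r)/14,\ 0,\ 0)$ |
| E | $3(70-r)/476$ | $(0,\ 0,\ -3(70-r)/238)$ |
| A | $3(70-r)/7378$ | $\frac{3(70-r)}{7378}(1,3,0)$ |

For $56<r<70$ all durations are positive. In the interior of each segment, $y$ has the signs of the corresponding regime. The last endpoint equals $\frac{70-r}{51646}(21,63,0)$. ∎

So the Poincaré map on the quotient sends a whole interval to the fixed point $r=63$, where the scale is multiplied by $1/7378$. We call a passage through B, C, D, E, A a *turn*.

### 3.4. Robustness of the self-similar trajectory

**Lemma 3.** *Fix $d_1,d_2$ and let $w=0$. For all $(\varepsilon,a,\nu)$ sufficiently close to the model values, system (4), (5) has the following properties.*

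(i) *From every point $\rho(21,r,0)$ with $58\le r\le66$, a trajectory makes one turn and arrives at $\rho'(21,r_*,0)$ with $\rho'<\rho/1000$. The number $r_*\in(58,66)$ does not depend on $\rho$ or $r$. The durations and endpoints depend continuously on the parameters.*

(ii) *From every point $(0,0,-z)$ with $z>0$, a trajectory passes through A and then makes infinitely many turns, each similar to the preceding one. It reaches $y=0$ in time less than $z$.*

*Proof.* The velocities in the five regimes depend continuously on the parameters. Their nonzero components keep their signs, and their zero components stay zero by (5). The strict inequalities for $x_3$ in D and for $x_2$ in E persist.

It remains to control the order of events. In B the gap $y_1$ must vanish before $y_2$. In C the gap $y_3$ must vanish before $y_2$. In D the gap $y_2$ must vanish before $y_1$. These are strict inequalities that do not involve $\rho$. By Lemma 2 they hold uniformly for $r\in[58,66]$, and so they persist. In E and in A only one gap moves towards zero.

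Regime E ends exactly on the ray $\{y_1=y_2=0,\ y_3<0\}$. Hence $r_*$ is determined by the velocity in A alone, and it is close to $63$. The bound on $\rho'$ follows from Lemma 2 by continuity. This proves (i).

A trajectory from $(0,0,-z)$ runs through A in time close to $z/31$. It arrives at $\rho(21,r_*,0)$ with $\rho$ close to $z/651$. Now apply (i) repeatedly. The first turn lasts less than $3\rho$, and the durations of the turns decrease with a constant ratio less than $1/1000$. This proves (ii). ∎

### 3.5. Conclusion of the proof of the first theorem

We must lead the initially empty network to the trajectory of Lemma 3, and check that the road queues do not run empty. We consider all parameters $(\varepsilon,a,\nu,h)$ with $\varepsilon>0$ small and $(a,\nu,h)$ close to (3). This is an open set of networks, so assertion (III) will follow together with (I) and (II).

The numbers below are the values for $\varepsilon=0$ and the data (3). The true values depend continuously on the parameters, and all inequalities used are strict. Initially $q=0$ and $y=-h$.

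*First phase.* No bypass is used, and queues form on $p_1,p_2,p_3$. The values $\lambda_1,\lambda_2,\lambda_3$ are given by (4), and $\lambda_5=\lambda_4=\lambda_3$. The arcs $p_4,p_5$ have gap zero, and they satisfy (2) because $a_4,a_5<a_3$. We get

$$
\dot q=(17,2,16,0,0),\qquad \dot y=(35,18,16).
$$

After time $4000$ we have $y=(0,-19,-10557)$ and $q=(68000,8000,64000,0,0)$.

*Second phase.* Queues form on $e_1$ and $p_4$, and $x=(18,0,0)$. The values $\lambda_1,\dots,\lambda_4$ are given by (4), and $\lambda_5=\lambda_4$. The arc $p_5$ has gap zero and satisfies (2) because $a_5<a_4$. We get

$$
\dot q=(-1,2,16,1,0),\qquad \dot y=(17,19,17).
$$

After time $1$ we have $y=(17,0,-10540)$ and $q_4=1$.

*Third phase.* Queues form on $e_2$ and $p_5$, and the system is in regime A. After time $340$ we have

$$
y=(357,1020,0)=17\,(21,60,0).
$$

Since $58<60<66$, Lemma 3 applies. The trajectory makes infinitely many turns, and from the second turn on each is a scaled copy of the preceding one. The first turn lasts less than $38$, and all later turns together last less than $1$. Hence $y$ reaches $0$ less than $400$ time units after the end of the first phase.

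*The road queues.* We check their positivity during this time, using (8) with $d_1=d_2=w=0$.

- The queues $q_1,q_2,q_3$ exceed $7000$ at the end of the first phase and decrease at rates less than $15$. They stay positive.
- The queue $q_5$ grows beyond $4000$ in the third phase. Afterwards it decreases at a rate less than $2$, so it stays positive.
- The queue $q_4$ grows in the second phase and in A and B. For the other regimes consider $I=2q_4+y_1-y_2$. It equals $19$ at the start of the third phase, and $\dot I=0$ in the model system by (7) and (8). Hence $I>18$ throughout for nearby parameters. In C, D and E we have $y_1\le0\le y_2$, and therefore $q_4>9$.

For small $\varepsilon$ all slopes and all flows on road arcs are positive. Every node other than $s$ has an incoming road arc with nonnegative gap. Thus Lemma 1 applies up to the accumulation moment $\theta_*$, and by Proposition 1 we have found the equilibrium arrival times.

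Consecutive regimes have different velocities, so each change of regime is a breakpoint. By (4), the slope of the sink is $(U-x_3)/(U-a_5)$, and it changes at each passage from A to B. Theorem 1 is proved. ∎

**Remark 1.** For the data (3), $\mu\to1/7378$ as $U\to\infty$. After $\theta_*$ the equilibrium continues with $x=(17,2,16)$ and all slopes equal to $1$. So the steady state is reached exactly at the accumulation moment.

## 4. Iterated accumulation of phases

### 4.1. Statement of the second theorem

**Theorem 2.**

(I) *In every network with $n$ nodes, the set of breakpoints is compact and well ordered, and its order type is less than $\omega^{n-1}$.*

(II) *For every $k\ge1$ there is an acyclic network with $6k+8$ nodes, integer capacities and transit times, and constant integer inflow, whose set of breakpoints has order type at least $\omega^k$.*

Hence $\omega^\omega$ is the least ordinal that bounds the number of phases in all networks. The largest possible order of accumulation grows linearly with the number of nodes. Assertion (I) is a short consequence of Proposition 1, and the main content of the theorem is (II).

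### 4.2. The upper bound

Let $\mathcal B$ be the set of breakpoints. By Proposition 1 it is bounded, and every $\theta\ge0$ is followed by an interval without breakpoints. So $\mathcal B$ is compact and well ordered, and it accumulates only from the left.

Let $Z(\theta)$ be the set of arcs with zero gap. Let $R(\theta)\le n-1$ be the rank of the linear forms $\ell_w-\ell_v$ with $vw\in Z(\theta)$. We claim that if $\theta^*\in\mathcal B$, then $R(\theta)<R(\theta^*)$ for all $\theta<\theta^*$ close to $\theta^*$.

The gaps that are nonzero at $\theta^*$ are nonzero in a neighbourhood of $\theta^*$, so $Z(\theta)\subset Z(\theta^*)$. Suppose that the ranks are equal. Then every form from $Z(\theta^*)$ is a linear combination of forms from $Z(\theta)$. The latter take the same values at $\theta$ and $\theta^*$, so $Z(\theta)=Z(\theta^*)$. By Proposition 1 the affine piece that starts at $\theta$ then extends beyond $\theta^*$, a contradiction.

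By the claim, $R\ge1$ on $\mathcal B$, and by induction $R\ge j+1$ on the $j$-th derived set of $\mathcal B$. The $(n-1)$-th derived set is therefore empty, which proves (I). ∎

### 4.3. Networks in series

Attach the source of a network $N'$ to the sink of a network $N$ with inflow $u$. The conditions of Lemma 1 then split. Those for $N$ are unchanged. Those for $N'$ are the usual ones, except that the slope of its source is the slope $f(\theta)$ of the sink of $N$. We call $f$ the *output* of $N$ and the *input* of $N'$.

The next lemma lets us switch on $N'$ at a chosen moment.

**Lemma 4.** *Suppose that $f$ takes finitely many values on $[0,\Theta]$, all positive, and let $0<\theta_1<\Theta$. One can insert a node and two parallel arcs, called a gate, between $N$ and $N'$ so that $N'$ has no queues up to $\theta_1$ and has input $f$ on $(\theta_1,\Theta)$.*

*Proof.* Choose an integer $K>\max f$ such that all capacities in $N'$ exceed $u/K$. The first arc of the gate has capacity $u/K$ and transit time $1$. The second has capacity at least $u/\min f$ and transit time $1+\int_0^{\theta_1}(K-f)$.

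Before $\theta_1$, all flow takes the first arc and then a shortest path of $N'$, and all nodes of $N'$ have slope $K$. The gap of the second arc is negative and reaches zero at $\theta_1$. After $\theta_1$ we give the new node the slope $f$, so both gaps in the gate stay constant. The first arc carries $uf/K$ and the second carries the rest. Condition (2) holds throughout. ∎

**Definition 2.** Let $0<f_0\le\bar f<f_1$ and $\Delta,c,T>0$. An output $f$ is a *pulse train of depth $k$ and length $\delta$* with these parameters if the following holds for some $\theta_0>T$, up to null sets.

(a) On $[0,\theta_0+\delta]$ the function $f$ takes finitely many values, all positive, and $f=\bar f$ on $(\theta_0-T,\theta_0)$.

(b) On $(\theta_0-T,\theta_0+\delta)$ every value of $f$ other than $f_1$ lies in $[f_0,\ f_1-\Delta(f_1-f_0)]$.

(c) The part of $(\theta_0,\theta_0+\delta)$ where $f=f_1$ is a union of disjoint intervals, called *pulses*, which are ordered with type $\omega^k$. Each pulse, of length $L$ say, is immediately followed by an interval of length $cL$ inside $(\theta_0,\theta_0+\delta)$ on which $f=f_0$.

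We call a set of parameters *$k$-realizable* if $f_0,\bar f,f_1$ are rational and the following holds. For arbitrarily small $\delta$, some acyclic network with $6k+8$ nodes and rational data has as its output a pulse train of depth $k$ and length $\delta$ with these parameters.

**Proposition 2.** *For every $k\ge0$ there are $k$-realizable sets of parameters with $\Delta=4^{-k-1}$ and with $f_1/f_0$ arbitrarily close to $1$.*

We prove this by induction in the next two subsections.

### 4.4. A single pulse

Take the network of Theorem 1 with integer $U$, and consider four consecutive phases D, E, A, B. In E and A we have $x_3=0$, so the output has the same value $f_1$ in both. Let $L$ be their total length. The outputs $f_D$ in D and $f_B$ in B are smaller than $f_1$.

Choose a rational $f_0$ with $\max(f_D,f_B)<f_0<f_1$, so close to $f_1$ that

$$
(f_0-f_D)\,|D|>(f_1-f_0)\,L,
$$

where $|D|$ is the length of the phase D. Attach a gate that opens at a moment $\theta_1$ of D, followed by a single arc of capacity $U/f_0$ and transit time $1$. The resulting network has $8$ nodes.

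The waiting time on the last arc grows at the rate $f_0-f_D$ from $\theta_1$ to the end of D. It then decreases at the rate $f_1-f_0$. While it is positive, the new output is $f_0$. By the choice of $f_0$, we can choose $\theta_1$ so that the queue runs empty exactly $\delta/2$ before the end of A. The output is then $f_1$ until the end of A. In B a queue forms again, and the output is $f_0$.

For small $\delta$ this is a pulse train of depth $0$, with $\bar f=f_0$, $\Delta=1/4$, $c=1$ and $T=L/2$. The transit time in the gate depends continuously and strictly monotonically on $\delta$, so it is rational for arbitrarily small values of $\delta$. This proves Proposition 2 for $k=0$.

### 4.5. Response of the basic network to a pulse train

Assume that Proposition 2 holds for $k$, and put $\Delta=4^{-k-1}$. Let $N$ be a network with inflow $u$ whose output is a pulse train as in that proposition. We attach to $N$ a gate followed by a copy of the basic network. This adds six nodes.

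In the copy we take $\nu=(18,16,22)$, and we take $a$ from (6) with

$$
d_1=16-2\Delta,\qquad d_2=16-\Delta.
$$

We multiply all its capacities by $u\varepsilon/f_0$, where $\varepsilon=1/U$ is chosen below. We measure flows in units of $u\varepsilon$, write slopes as $f_0(1+\varepsilon\lambda_i)$, and put $\sigma=f_0\varepsilon\theta$. Then the equations of Section 3.2 hold, with the input written as $f=f_0(1+\varepsilon w)$. In what follows, "$\varepsilon$ small" means small in terms of $\Delta$ only.

*Step 1. The threshold.* We call the regime $(0,0,0)$ the *rest regime*. In the model system it has

$$
x=(17-w/2,\ 2,\ 16-w/2).
\tag{9}
$$

Hence, for small $\varepsilon$, the flow $x_3$ in this regime vanishes at a unique value $w^*(\varepsilon)$. This value is continuous in $\varepsilon$, and $w^*(0)=32$.

In the regime $(0,0,-)$ the model system has

$$
x=(17-w/2,\ 18-w/2,\ 0),\qquad \dot y_3=32-w.
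$$

For $\varepsilon>0$, the solutions in these two regimes coincide at $w=w^*(\varepsilon)$. So for small $\varepsilon$ and $w$ slightly above $w^*(\varepsilon)$, the regime $(0,0,-)$ has $x$ close to $(1,2,0)$ and satisfies the inequalities required after (5). In it $\dot y_3=-\eta$, where $\eta>0$ tends to zero as $w$ decreases to $w^*(\varepsilon)$.

*Step 2. Choice of $\varepsilon$.* Take a $k$-realizable set of parameters with $f_1/f_0$ close to $1$. The equation

$$
1+\varepsilon w^*(\varepsilon)=f_1/f_0
$$

has a smallest positive root $\varepsilon_*$, which tends to zero as $f_1/f_0\to1$. Choose a rational $\varepsilon$ slightly less than $\varepsilon_*$. Then the input $f_1$ corresponds to a value of $w$ slightly above $w^*(\varepsilon)$, and we can arrange that $0<\eta<c$. These choices do not depend on $\delta$.

By (b), all other input values on $(\theta_0-T,\theta_0+\delta)$ satisfy $0\le w\le32-16\Delta$. For these values and small $\varepsilon$, formulas (8) and (9) show that the rest regime satisfies the inequalities required after (5), and that

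$$
x_3\ge7\Delta,\qquad \dot q_4>0,\qquad \dot q_5>0.
\tag{10}
$$

Indeed, the model values are $x_3\ge8\Delta$, $\dot q_4=d_1-w/2\ge6\Delta$ and $\dot q_5=\Delta$.

*Step 3. Filling the road queues.* Open the gate at a moment $\theta_1\in(\theta_0-T,\ \theta_0-T/2)$ for which its transit time is rational. The input of the copy is then the constant $\bar f$.

While the bypasses are unused, the copy behaves as in the first phase of Section 3.5. Since $a_4,a_5<a_3$, we have $q_4=q_5=0$. The queues $q_1,q_2,q_3$ grow, with model rates $33-2\Delta-w$, $2+\Delta$ and $\Delta$, which are all positive.

Fix a small $T'>0$, and choose $\theta_2\in(\theta_0-2T',\ \theta_0-T')$ with $\theta_2-\theta_1$ rational. Give the road arcs transit time $1$. Choose $h_1,h_2,h_3>0$ so that all three gaps $y_j$ reach zero at $\theta_2$. These numbers are rational.

From $\theta_2$ to $\theta_0$ the copy is in the rest regime, and by (10) the queues $q_4,q_5$ grow. If $T'$ is small enough compared with $T$, then $q_1,q_2,q_3$ lose at most half of their values. Thus at $\theta_0$ all five road queues exceed a positive constant that does not depend on $\delta$. Their rates of change are bounded independently of $\delta$. For small $\delta$ they therefore stay positive on $(\theta_0,\theta_0+\delta)$.

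*Step 4. The response to the pulses.* Consider an input pulse of length $L$, measured in the time $\sigma$. During it the copy moves in the regime $(0,0,-)$ from $y=0$ to $(0,0,-\eta L)$. The pulse is followed by an interval of length $cL$ on which $w=0$. By Lemma 3(ii), the copy passes through A, makes infinitely many turns, and returns to $y=0$ in time less than $\eta L<cL$.

The excursions caused by different pulses are therefore disjoint. Outside them we keep the copy in the rest regime that corresponds to the current input. This defines bounded slopes and flows almost everywhere. Each excursion has total increment zero in $y$, so the integral of $\dot y$ vanishes outside the excursions, as required. By Lemma 1 we have constructed the equilibrium on $[0,\theta_0+\delta]$.

*Step 5. The new output.* After $\theta_2$ the output of the copy is

$$
f_0\,\frac{U-x_3}{U-a_5}.
$$

Let $f_1'$ be its value for $x_3=0$. Let $f_0'$ be its value when $e_3$ has a queue, that is, for

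$$
x_3=\bar x:=\frac{\nu_3U}{U-a_5+\nu_3}.
$$

The number $\bar x$ is close to $22$. The ratio $f_1'/f_0'=(U-a_5+\nu_3)/(U-a_5)$ tends to $1$ as $\varepsilon\to0$.

We have $x_3=0$ exactly during the input pulses and in the regimes A and E. At all other moments after $\theta_2$ we have $7\Delta\le x_3\le\bar x$, by (10) and the table in Section 3.2. Hence (b) holds for the new output with $\Delta/4$ in place of $\Delta$. Condition (a) holds with $T'$ in place of $T$, and with the output of the rest regime for the input $\bar f$ in place of $\bar f$. All three new levels are rational.

Each input pulse gives rise to a sequence of output pulses. The first consists of the input pulse and the phase A that follows it. Each later one consists of the phases E and A of one turn. Every output pulse is followed by a phase B, where the output is $f_0'$.

By scale invariance, the ratio of the length of this phase B to the length of the pulse takes only two values: one for the first pulse and one for all later pulses. Neither depends on $L$ or $\delta$. So (c) holds with a new constant $c'>0$, and the output pulses have order type $\omega\cdot\omega^k=\omega^{k+1}$. This proves Proposition 2. ∎

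### 4.6. Conclusion of the proof of the second theorem

The right endpoint of every pulse is a breakpoint. Proposition 2 therefore gives an acyclic network with $6k+8$ nodes and rational data whose breakpoints contain a set of type $\omega^k$.

Multiplying the inflow and all capacities by a common factor does not change $\ell$. Multiplying all transit times by a common factor only rescales time. Hence the data can be made integer, and Theorem 2 is proved. ∎

**Remark 2.** The sequences of regimes in Theorem 1 are eventually periodic. We do not know whether the Poincaré map of a larger network can contain a horseshoe, as it does in [11]. Nor do we know whether it is decidable if a given integer network has finitely many phases.
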